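\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem*{Conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\scH}{\mathscr{H}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Ric}{\operatorname{Ric}}
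\newcommand{\diverg}{\operatorname{div}}

\title{Minimal hypersurfaces for generic metrics in dimensions up to $11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for a $C^\infty$-generic metric on a closed manifold of dimension at most $11$, every conically minimizing hypersurface is smooth and nondegenerate. This class is defined by a condition near the singular set only. It allows any Morse index and non-minimizing tangent cones, and in dimension $8$ it contains every locally stable minimal hypersurface. The result therefore extends the theorem of Li and Wang. In dimensions $n+1\geq 12$ we bound the dimension of the singular set by $n-10-\epsilon_n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal hypersurfaces that variational methods produce in a closed Riemannian manifold $(M^{n+1},g)$ are smooth when $n+1\leq 7$. From dimension eight on, they can have a singular set of codimension seven \cite{SS}. One expects such singularities, like Jacobi fields, to disappear when the metric is perturbed. For Jacobi fields this is a theorem of White. Throughout, $\cG$ denotes either the space of smooth metrics on $M$ or a single conformal class, with the $C^\infty$ topology.

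\begin{Thm}[White \cite{W91}, {\cite[Theorem 4]{W19}}]\label{Thm_White}
For generic $g\in\cG$, every smooth closed embedded minimal hypersurface is nondegenerate.
\end{Thm}

A minimal hypersurface is \textbf{locally stable} (an LSMH) if it is stable in a neighborhood of each point of $M$. Li and Wang \cite[Theorem 1.2]{LW} proved that for a generic metric on a closed $8$-manifold, every LSMH is regular and nondegenerate. They conjectured the same for min-max hypersurfaces in all dimensions. The direct extension of their theorem would be the following.

\begin{Conj}
For a generic metric on $M^{n+1}$, every LSMH is regular and nondegenerate.
\end{Conj}

Even for homology minimizers this is known only when $n+1\leq 11$ \cite{CMSW}. We prove it in that range for a class of hypersurfaces which, when $n+1=8$, contains all LSMH.

Let $\Sigma$ be a minimal hypersurface, $F\subset\Sing\Sigma$ a finite set and $c>0$. Put $\rho_F=\min\{1,\dist(\cdot,F)\}$, with $\rho_\emptyset\equiv1$, and
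\[
\cN_c(\Sigma,F):=\{x\in M:\dist(x,\Sigma)<c\,\rho_F(x)\}.
\]
This is a neighborhood of $\overline\Sigma\setminus F$ that pinches conically at the points of $F$.

\begin{Def}\label{Def_CMH}
$\Sigma$ is a \textbf{conically minimizing hypersurface (CMH)} with \textbf{vertex set} $F$ if:
\begin{enumerate}[(a)]
\item no tangent cone of $\Sigma$ at a point of $F$ is invariant under a nonzero translation;
\item there are $c>0$ and an open set $U\supset\Sing\Sigma$ such that $\Sigma$ bounds in $U$ a set that minimizes perimeter in $U\cap\cN_c(\Sigma,F)$.
\end{enumerate}
\end{Def}

The set $U$ may be as small as we like, so every regular minimal hypersurface is a CMH. A CMH may have any index and may be one-sided. At a vertex, the tangent cone need not be minimizing, unique, or smooth away from the origin. Our main result is the following.

\begin{Thm}\label{Thm_Main}
Let $M^{n+1}$ be a closed manifold with $n\geq7$. For generic $g\in\cG$, every CMH $\Sigma\subset(M,g)$ has the following properties.
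\begin{enumerate}[(i)]
\item If $n+1\leq11$, then $\Sigma$ is regular and nondegenerate.
\item If $n+1\geq12$, then every vertex set of $\Sigma$ is empty, and
\[
\dim\Sing\Sigma\leq n-10-\epsilon_n,
\]
where $\epsilon_n>0$ is the constant of \cite{CMSW}.
\end{enumerate}
\end{Thm}

A singular point is \textbf{strongly isolated} if some tangent cone there has multiplicity one and a smooth link. At such a point, condition (b) follows from stability alone.

\begin{Prop}\label{Prop_Stable}
Suppose that $q\in\Sing\Sigma$ is strongly isolated and that $\Sigma$ is stable near $q$. Then for some $c>0$ and some ball $U$ centered at $q$, $\Sigma$ bounds in $U$ a set that minimizes perimeter in $U\cap\cN_c(\Sigma,\{q\})$.
\end{Prop}

\begin{Cor}\label{Cor_LSMH}
Let $8\leq n+1\leq11$ and let $g\in\cG$ be generic. Let $\Sigma$ be an LSMH that is a minimizing boundary in some open set containing all its singular points that are not strongly isolated. Then $\Sigma$ is regular and nondegenerate. When $n+1=8$, the hypothesis holds for every LSMH.
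\end{Cor}

\begin{Rem}
The last sentence is the $C^\infty$ case of the theorem of Li and Wang. We do not treat $C^{k,\alpha}$ metrics. We also do not prove the Conjecture in dimensions $9$ to $11$, because we do not know whether every LSMH, or every min-max hypersurface, is a CMH there. Our proof needs to exchange pieces of two nearby hypersurfaces near their singular sets, and stability alone does not seem to permit this.
\end{Rem}

Generic regularity of minimizers goes back to Hardt--Simon \cite{HS} and Smale \cite{Sm} in dimension $8$. It was extended to dimensions $9$ and $10$ by Chodosh--Mantoulidis--Schulze \cite{CMS}, and to dimension $11$ by Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW}. Carlotto--Li--Wang \cite{CLW} generically excluded singular minimal hypersurfaces all of whose singularities are strongly isolated, in every dimension. They allow unstable cones, which we do not.

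The closest work in dimensions $9$ to $11$ is that of Caniato--Gaudet--Sarnataro--Schulze--Talipov \cite{CGSST}, which follows Chodosh--Liokumovich--Spolaor \cite{CLS}. For generic metrics with $\Ric>0$, they realize the first width by a smooth hypersurface of index one. They show that the min-max hypersurface minimizes near its singular set, so it is a CMH without vertices, and they then apply \cite{CMSW} to a local Plateau problem. We use \cite{CMSW} in the same region. The difference is that Theorem \ref{Thm_Main} controls all hypersurfaces of the class at once, with no assumption on curvature or index, and allows non-minimizing singular points.

\subsection{Outline of the proof}
As in \cite{LW}, we split the bad hypersurfaces into countably many families and prove a Sard-type theorem for each.

Take two nearby members $\Sigma,\Sigma'$ of one family, whose metrics differ only away from the singular set. We exchange their upper and lower parts near the singular set and compare areas. At a vertex the exchange is not admissible, and we undo it at the scale where the two hypersurfaces separate. The cost of doing so is bounded. At $R$ times that scale the hypersurfaces look like two crossing cones, and rounding the corner gains a multiple of $R^{n-2}$. So the pair behaves as if both were minimizing. This step replaces the cone decomposition and the growth estimates of \cite{LW}.

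Next we restrict to a finite-dimensional space $V$ of conformal factors. The exchange inequality lets us parametrize the family by a subset of $V$, in the manner of Minty \cite{Mi}, so that the metric is a Lipschitz function of the parameter. Along the lines in one fixed direction, the hypersurfaces are disjoint near the singular set. If there is a vertex, each such line contains at most one point of the family. If there is none, \cite{CMSW} shows that it contains a null set of them. Fubini's theorem finishes the proof.

\subsection{Organization of the paper}
Section \ref{Sec_Prelim} collects the results that we quote. Part \ref{Part_1} defines the families, deduces Theorem \ref{Thm_Main} from two statements about them, and gives applications. Part \ref{Part_2} proves those two statements. Appendix \ref{App_Stable} proves Proposition \ref{Prop_Stable}, and Appendix \ref{App_Sep} contains a distance estimate.

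\section{Preliminaries}\label{Sec_Prelim}

We assume $n\geq7$. A \textbf{minimal hypersurface} is a smooth embedded hypersurface $\Sigma$ of finite area whose varifold is stationary and whose singular set $\Sing\Sigma=\overline\Sigma\setminus\Sigma$ has $\scH^{n-2}$-measure zero. We always take $\Sigma$ to be the full regular part of $\overline\Sigma$. We use the following notation.
\begin{itemize}
\item $\BB$ denotes Euclidean balls and $B$ geodesic balls.
\item $\Sigma_{q,r}:=r^{-1}\exp_q^{-1}(\Sigma)\subset T_qM$, with the Euclidean metric.
\item $\Sigma$ \textbf{bounds} $\Omega$ in $U$ if the perimeter measure of $\Omega$ in $U$ is $\scH^n\llcorner\Sigma$. We then represent $\Omega$ as a union of components of $U\setminus\overline\Sigma$.
\item $\Omega$ \textbf{minimizes perimeter} in an open set $W$ if $\Per(\Omega;W)\leq\Per(\Omega';W)$ whenever $\Omega\Delta\Omega'\Subset W$.
\end{itemize}

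We use the standard theory of minimizing boundaries \cite{Ma, Si}. Their singular sets have dimension at most $n-7$, and a point touched by a ball from the complement is regular. They are compact under varifold convergence, with multiplicity one. The convergence is smooth near regular points of the limit. For any two sets of finite perimeter we have, as measures,
\begin{equation}\label{Equ_Submod}
\Per(\Omega\cup\Omega';\cdot)+\Per(\Omega\cap\Omega';\cdot)\leq\Per(\Omega;\cdot)+\Per(\Omega';\cdot).
\end{equation}

\subsection{Intersections}
\begin{Thm}[Ilmanen {\cite[Theorem A]{Il}}]\label{Thm_Ilm}
Let $\Sigma,\Sigma'$ be minimal hypersurfaces in an open set. If $\scH^{n-2}(\overline\Sigma\cap\overline{\Sigma'})=0$, then $\overline\Sigma\cap\overline{\Sigma'}=\emptyset$. If $\overline\Sigma$ is connected, then so is $\Sigma$.
\end{Thm}

\begin{Lem}\label{Lem_Cross}
If $\overline\Sigma\cap\overline{\Sigma'}\neq\emptyset$, then either $\Sigma$ and $\Sigma'$ meet transversally at some point, or a component of $\Sigma$ and a component of $\Sigma'$ have the same closure.
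\end{Lem}
\begin{proof}
By Theorem \ref{Thm_Ilm} there is a common regular point. If the tangent planes agree there, the two hypersurfaces are graphs whose difference solves a linear elliptic equation. By the Hopf lemma, the difference either has a zero with nonzero gradient or vanishes identically. In the latter case we use unique continuation, noting that a closed $\scH^{n-2}$-null set does not disconnect an $n$-manifold.
\end{proof}

\subsection{Families of minimizers}
\begin{Thm}[{\cite[Corollary 1.6]{CMSW}}]\label{Thm_CMSW}
Let $\{\Sigma_s\}_{s\in I}$, $I\subset\RR$, be minimizing boundaries with pairwise disjoint supports in a Riemannian $(n+1)$-manifold without boundary. Suppose that their singular sets lie in a fixed compact set, and that the function equal to $s$ on $\overline{\Sigma_s}$ is Lipschitz. Then for almost every $s\in I$, $\Sing\Sigma_s=\emptyset$ if $n+1\leq11$, and $\dim\Sing\Sigma_s\leq n-10-\epsilon_n$ if $n+1\geq12$.
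\end{Thm}

We may assume $\epsilon_n<1$. Call $d$ an \textbf{admissible exponent} if $n\leq10$ and $d=0$, or if $n\geq11$ and $d>n-10-\epsilon_n$ is rational. Let $\scH^d_\infty$ be the Hausdorff content with respect to a fixed background metric. The conclusion of Theorem \ref{Thm_CMSW} says that $\scH^d_\infty(\Sing\Sigma_s)=0$ for all admissible $d$.

\part{Generic Regularity}\label{Part_1}

\section{Compact Families}\label{Sec_Families}

Let $\Lambda_0(n)$ and $\varepsilon(\Lambda)$ be the constants of Lemma \ref{Lem_Vertex} below. We always write $c=\Lambda^{-2}$. We say that $\Sigma$ is \textbf{$(\Lambda,\varepsilon)$-conical at $q$ below scale $r_0$} if for all $r<r_0$ and all unit vectors $a$,
\begin{equation}\label{Equ_Conical}
\int_{\Sigma_{q,r}\cap\BB_1}(x\cdot\nu)^2\leq\varepsilon,\qquad
\int_{\Sigma_{q,r}\cap\BB_1}(a\cdot\nu)^2\geq\Lambda^{-1}.
\end{equation}

Fix a countable base of balls in $M$. A \textbf{type} consists of:
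\begin{itemize}
\item a finite union $U$ of these balls, and a finite union $Z\subset U$ of their closures;
\item integers $k\geq0$ and $\Lambda\geq\Lambda_0$;
\item a rational $r_0\in(0,1/4)$ and an admissible exponent $d$.
\end{itemize}
There are countably many types.

\begin{Def}\label{Def_K}
The family $\cK$ of a given type is the set of tuples $\kappa=(g,\Sigma,\Omega,F)$, where $\Sigma$ is a connected $g$-minimal hypersurface and $F=(q_1,\dots,q_k)$ is a list of points of $\overline\Sigma\cap Z$, such that the following hold.
\begin{enumerate}[(K1)]
\item $\scH^n(\Sigma\cap B(x,r))\leq\Lambda r^n$ for all $x$ and $r$. The injectivity radius, $\dist(Z,M\setminus U)$, and $\dist(q_i,q_l)$ for $i\neq l$ are all at least $4r_0$.
\item Every $x\in\overline\Sigma\setminus Z$ is regular, and $\dist(\exp_x(\pm r_0\nu),\Sigma)=r_0$.
\item $\Sigma$ bounds $\Omega$ in $U$, and $\Omega$ minimizes perimeter in $U\cap\cN_c(\Sigma,F)$.
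\item $\Sigma$ is $(\Lambda,\varepsilon(\Lambda))$-conical at each $q_i$ below scale $r_0$.
\item Either $k\geq1$, or $\scH^d_\infty(\Sing\Sigma)\geq r_0$.
\end{enumerate}
We give $\cK$ the topology of smooth convergence of $g$, varifold convergence of $\Sigma$, $L^1(U)$ convergence of $\Omega$ and convergence of $F$. It is separable and metrizable. We put $\Pi(\kappa)=g$.
\end{Def}

The first statement that we need is of Sard type.

\begin{Thm}\label{Thm_Sard}
Every $\kappa_0\in\cK$ has a closed neighborhood $\cK_0\subset\cK$ for which there is a nonzero finite-dimensional space $\mathcal F\subset C^\infty(M)$ with the following property. For every metric $g$, the set
\[
\{f\in\mathcal F: e^{f}g\in\Pi(\cK_0)\}
\]
has Lebesgue measure zero in $\mathcal F$.
\end{Thm}

The second says that the families are relatively compact over the metrics and cover everything that we wish to exclude.

\begin{Thm}\label{Thm_Decomp}
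\leavevmode
\begin{enumerate}[(i)]
\item For each type, $\Pi$ is a proper map on $\cK$. If $\kappa_j\to\kappa$ in $\cK$, then $\overline{\Sigma_j}\to\overline\Sigma$ in Hausdorff distance, and the convergence is smooth with multiplicity one near every point of $\Sigma$.
\item Suppose that $(M,g)$ contains a CMH $\Sigma$ that has a nonempty vertex set or has $\scH^d_\infty(\Sing\Sigma)>0$ for some admissible $d$. Then $g\in\Pi(\cK)$ for some type.
\end{enumerate}
\end{Thm}

These are proved in Sections \ref{Sec_Sard} and \ref{Sec_Decomp}, respectively. The proof of Theorem \ref{Thm_Decomp} does not use Theorem \ref{Thm_Sard}.

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{Thm_Main}]
By the Lindel\"of property, each family $\cK$ is covered by countably many of the neighborhoods $\cK_0$ of Theorem \ref{Thm_Sard}. Each $\Pi(\cK_0)$ is closed, by Theorem \ref{Thm_Decomp}(i). By Theorem \ref{Thm_Sard}, every metric is a limit of conformal metrics outside $\Pi(\cK_0)$. Hence $\Pi(\cK_0)\cap\cG$ is nowhere dense in $\cG$, and the union of $\Pi(\cK)\cap\cG$ over all types is meager.

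Let $g$ lie outside this union and satisfy the conclusion of Theorem \ref{Thm_White}. By Theorem \ref{Thm_Decomp}(ii), every CMH has only the empty vertex set, and has $\scH^d_\infty(\Sing\Sigma)=0$ for all admissible $d$. This gives both (i) and (ii).
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{Cor_LSMH}]
Let $U_1$ be the given open set and put $F=\Sing\Sigma\setminus U_1$. Strongly isolated points are isolated in $\Sing\Sigma$ \cite{Si83}. So $F$ is finite and $\Sing\Sigma\setminus F$ is compact. Shrink $U_1$ and the balls given by Proposition \ref{Prop_Stable} until they are pairwise disjoint, and let $U$ be their union. A nonflat cone with smooth link has no translation symmetry. Hence $\Sigma$ is a CMH with vertex set $F$, and Theorem \ref{Thm_Main} applies.

When $n+1=8$, every singular point of an LSMH is strongly isolated, by \cite{SS} and \cite[Theorem B]{Il}; see \cite[Section 2.2]{LW}. We can then take $U_1=\emptyset$.
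\end{proof}

\begin{Cor}
In every dimension, for generic $g\in\cG$, at each singular point of a CMH some tangent cone splits off a line. In particular, no CMH has a strongly isolated singular point.
\end{Cor}
\begin{proof}
A singular point where this fails can be added to the vertex set, since doing so only shrinks $\cN_c(\Sigma,F)$.
\end{proof}

The regularity statements also hold in a measure-theoretic sense.

\begin{Cor}
Fix a metric $g$. For a prevalent set of $f\in C^\infty(M)$, in the sense of \cite{HSY}, every CMH in $(M,e^fg)$ is regular if $n+1\leq11$, and satisfies Theorem \ref{Thm_Main}(ii) if $n+1\geq12$.
\end{Cor}
\begin{proof}
By Theorem \ref{Thm_Sard}, each closed set $\{f:e^fg\in\Pi(\cK_0)\}$ is shy, with probe $\mathcal F$. A countable union of shy sets is shy \cite{HSY}.
\end{proof}

\part{Technical Work}\label{Part_2}

\section{Analysis on Minimal Hypercones}

Two distinct cones cross, and the corner of their union carries a large amount of excess area.

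\begin{Lem}\label{Lem_Cones}
Let $C,C'\subset\RR^{n+1}$ be open cones bounded by minimal hypercones, neither of which is invariant under a nonzero translation. Let $a\in\RR^{n+1}$, and assume that $C\neq a+C'$ and $C'\neq\RR^{n+1}\setminus\overline C$.

Then there is a regular point $p\in\partial C$ with $|p|=1$ such that for every small $\delta>0$ there is $\gamma>0$ with the following property. For all large $R$, the boundaries $\partial C$ and $a+\partial C'$ are smooth in $B=\BB(Rp,\delta R)$ and meet there in an $\scH^n$-null set. Moreover, some diffeomorphism $\Psi$ compactly supported in $B$ satisfies
\[
\Per\big(\Psi(C\cup(a+C'));B\big)\leq\Per\big(C\cup(a+C');B\big)-\gamma R^{n-2}.
\]
\end{Lem}
\begin{proof}
The regular parts of both boundaries are connected, by Theorem \ref{Thm_Ilm}.

\smallskip\noindent\textit{Case I: $\partial C\neq\partial C'$.} Both contain the origin. By Lemma \ref{Lem_Cross} they meet transversally at some $p$, and we may take $|p|=1$. The boundary of $C\cup C'$ has a corner at $p$, so it is not stationary there. A diffeomorphism supported in $\BB(p,\delta)$ therefore lowers its area by some $2\gamma>0$. For large $R$, the same map lowers the perimeter of $C\cup(a/R+C')$ by $\gamma$. Rescaling gives the gain $\gamma R^n$.

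\smallskip\noindent\textit{Case II: $\partial C=\partial C'$.} Then $C'=C$ and $a\neq0$. Let $\nu$ be the outer normal. The Jacobi field $v=a\cdot\nu$ is homogeneous of degree zero and is not identically zero.

We claim that $v$ changes sign. Otherwise $|v|$ is a positive solution of $\Delta v+|A|^2v=0$ on the regular part of the link. Then $\int|A|^2\eta^2\leq\int|\nabla\eta|^2$ for all test functions $\eta$ on that regular part. The singular set of the link has zero capacity, so $A\equiv0$. Thus $\partial C$ is a hyperplane, which is excluded.

Choose $p\in\partial\{v>0\}$ regular with $|p|=1$. By the strong maximum principle, $v^+$ is not a weak Jacobi field near $p$. So there is a test function $\xi$ on $\partial C\cap\BB(p,\delta/2)$ with $Q(v^++\xi)<Q(v^+)$, where $Q$ is the second variation form restricted to that ball.

Near $p$, the boundary $a/R+\partial C$ is the graph over $\partial C$ of a function $w_R$ with $Rw_R\to v$ smoothly. The boundary of $C\cup(a/R+C)$ is the graph of $w_R^+$. Take a diffeomorphism that adds $\xi/R$ to the normal height near $\partial C$. It changes the area by
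\[
\tfrac12R^{-2}\big(Q(v^++\xi)-Q(v^+)+o(1)\big).
\]
Rescaling gives the gain $\gamma R^{n-2}$. The two boundaries are distinct, so they meet in a null set by unique continuation.
\end{proof}

Let $\Sigma,\Sigma'$ bound $\Omega,\Omega'$ in a ball $B$ centered at $q$, and let $q'\in B$. Their \textbf{separation radius} is the least $r\geq\dist(q,q')$ such that
\begin{equation}\label{Equ_SepRad}
\max\{\dist(x,\Sigma),\dist(x,\Sigma')\}\leq\tfrac c4\dist(x,q)
\end{equation}
for all $x\in(\Omega\Delta\Omega')\cap B$ with $\dist(x,q)>r$.

\begin{Lem}\label{Lem_Vertex}
There is $\Lambda_0(n)$ such that for each $\Lambda\geq\Lambda_0$ there is $\varepsilon=\varepsilon(\Lambda)>0$ with the following property. Let $B=B(q,1/\varepsilon)$ be a geodesic ball whose metric is $\varepsilon$-close to the Euclidean one in $C^4$, in normal coordinates. Let $\Sigma\ni q$ and $\Sigma'\ni q'$ be the closures of minimal hypersurfaces in $B$, with area ratios at most $\Lambda$, bounding $\Omega$ and $\Omega'$. Suppose that:
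\begin{enumerate}[(a)]
\item $\Omega$ minimizes perimeter in $\cN:=B\cap\{\dist(\cdot,\Sigma)<c\dist(\cdot,q)\}$, and $\Omega'$ does so in the corresponding set for $\Sigma'$ and $q'$;
\item $\Sigma$ and $\Sigma'$ are $(\Lambda,\varepsilon)$-conical at $q$ and $q'$, respectively, below scale $1/(2\varepsilon)$;
\item the separation radius is $1$.
\end{enumerate}
Then there are a ball $B'\Subset\cN\setminus B(q,3)$ and a diffeomorphism $\Psi$ compactly supported in $B'$ such that
\[
\Per(\Psi(\Omega\cup\Omega');B')<\Per(\Omega\cup\Omega';B')-2\scH^n(\partial B(q,2)).
\]
\end{Lem}
\begin{proof}
Take counterexamples with $\varepsilon_j\to0$, in normal coordinates at $q_j$. By (a), $\Omega_j$ minimizes in a ball of radius $c|x|/2$ around each point $x$ of $\Sigma_j$ that is not too close to $\partial B$. The same holds for $\Omega_j'$ with $|x|$ replaced by the distance to $q_j'$. After passing to a subsequence, $q_j'\to a$, $\Omega_j\to C$ and $\Omega_j'\to a+C'$. The limit boundaries are minimal hypersurfaces, and the convergence is smooth near their regular points. By \eqref{Equ_Conical}, $C$ and $C'$ are cones without translation symmetry.

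Suppose that $C=a+C'$. Blowing down gives $C=C'$, so $a=0$. By (c), there are then points $x_j\in\Omega_j\Delta\Omega_j'$ with $|x_j|\to1$ that violate \eqref{Equ_SepRad}. Their limit is not on $\partial C$. Near that limit both sets agree with $C$ for large $j$, a contradiction.

Suppose that $C'=\RR^{n+1}\setminus\overline C$. If $x\notin\partial C$, then $Rx$ is an interior point of $C\Delta(a+C')$ for large $R$. So \eqref{Equ_SepRad} gives $\dist(x,\partial C)\leq c|x|/4$ for all $x$. There are then at least $c_nc^{-n-1}$ disjoint balls of radius $c$ in $\BB_3$ centered on $\partial C$. By monotonicity, $\partial C\cap\BB_3$ has area at least $c_n'\Lambda^2$. This exceeds $3^n\Lambda$ if $\Lambda_0$ is large.

Hence Lemma \ref{Lem_Cones} applies. Take $\delta\leq c/4$, and take $R\geq6$ so large that $\gamma R^{n-2}>3\scH^n(\partial\BB_2)$. In $\BB(Rp,\delta R)$ the boundaries of $\Omega_j\cup\Omega_j'$ converge as varifolds to that of $C\cup(a+C')$, because the two smooth limits meet in a null set. The conclusion therefore holds for large $j$, a contradiction.
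\end{proof}

\section{Estimates on Graphical Functions}\label{Sec_Graph}

\subsection{Setup}
Fix $\kappa_0=(g_0,\Sigma_0,\Omega_0,F_0)\in\cK$. By (K4) and (K5), $\Sing\Sigma_0\neq\emptyset$. Let $L=\Delta+|A|^2+\Ric(\nu,\nu)$ be the Jacobi operator of $\Sigma_0$, acting on normal sections, and let $Q$ be the associated bilinear form. On $\Sigma_0\cap U$ we identify sections with functions, using the outer normal of $\Omega_0$.

Choose a smooth function $\zeta\geq0$ on $M$ whose zero set is $\Sing\Sigma_0$. Let $b>0$ be a regular value of $\zeta|_{\Sigma_0}$, so small that $\{\zeta\leq2b\}\subset U$ and $\scH^n(\Sigma_0\cap\{\zeta\leq2b\})<\sigma$. Here $\sigma$ is the constant of Lemma \ref{Lem_Sep}. Take $\delta\in(0,b/5)$ such that $[b-\delta,b+5\delta]$ contains no critical value, and put
\[
D_t:=\Sigma_0\cap\{\zeta\geq b+t\delta\},\quad D:=D_1,\quad D^\circ:=\Int D_0,\quad G:=D_1\setminus\Int D_4.
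\]
The sets $D_t$, $-1\leq t\leq5$, are compact smooth domains that decrease in $t$. Fix two smooth functions on $D_{-1}$:
\begin{itemize}
\item $\chi\in[0,1]$, with $\chi=1$ outside $D_3$ and $\chi=0$ on $D_4$;
\item $\psi\geq0$, vanishing outside $D_0\setminus D_2$, with $\psi=e^{-1/(\zeta-b)}$ on $D^\circ\setminus D$.
\end{itemize}
The leading term of $L\psi$ as $\zeta\downarrow b$ is $(\zeta-b)^{-4}|\nabla\zeta|^2\psi$. So we can take $\delta$ small enough that
\begin{equation}\label{Equ_psi}
\cL\psi\geq\psi\quad\text{on }D^\circ\setminus D
\end{equation}
for every operator $\cL$ whose coefficients are sufficiently close to those of $L$.

Let $T=\{\exp^{g_0}_y(s):y\in D_{-1},\ s\perp T_y\Sigma_0,\ |s|\leq\tau\}$. We take $\tau$ so small that $T$ is an embedded tube, $T\cap\overline{\Sigma_0}=D_{-1}$, and the part of $T$ over $D_{-1}\setminus\Int D_5$ lies in $U$. Let $O$ be the complement in $M$ of the part of $T$ over $D$. For $\kappa$ near $\kappa_0$, the set $\overline\Sigma\cap T$ is the graph of a section $u$ over $D_{-1}$, and $u\to0$ smoothly as $\kappa\to\kappa_0$. We write the $g$-area of a graph as
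\[
\cA_g(v)=\int_{D_{-1}}J_g(y,v,\nabla v).
\]

Let $V$ be a finite-dimensional space of smooth sections with compact support in $\Int D$. Fix a cutoff $\beta$ supported in $[0,\tau)$ and equal to $1$ near $0$. For $\phi\in V$ define
\[
f_\phi(\exp_y^{g_0}s):=-\beta(|s|)\langle\phi(y),s\rangle,\qquad g^\phi:=e^{2f_\phi/n}g,
\]
where $f_\phi=0$ outside $T$. Then $g^\phi=g$ on $O$.

A \textbf{converging sequence of pairs} consists of $\kappa_j,\kappa_j'\in\cK$, both tending to $\kappa_0$, with $g_j'=g_j^{\phi_j}$ for some $\phi_j\in V$. Then $\phi_j\to0$. We drop the index $j$ and put
\[
w:=u'-u,\qquad m:=\|w\|_{L^2(D)}+\|\phi\|_{L^2}.
\]
The notion is symmetric: reversing the pair replaces $(w,\phi)$ by $(-w,-\phi)$.

\subsection{The exchange inequality}
For a small Lipschitz section $z$, let
\[
\Phi(z):=\cA_g(u+z)-\cA_g(u)+\cA_{g'}(u'-z)-\cA_{g'}(u').
\]

\begin{Prop}\label{Prop_Exchange}
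Consider a converging sequence of pairs.
\begin{enumerate}[(i)]
\item Let $z=z_j$ tend to zero in the Lipschitz norm, vanish on $D_4$, and equal $w^+$ near $\partial D_{-1}$. Then $\Phi(z)\geq0$ for large $j$.
\item If $w<0$ on $G$ and $j$ is large, then $k=0$ and $\overline\Sigma\cap\overline{\Sigma'}\cap O=\emptyset$.
\end{enumerate}
\end{Prop}
\begin{proof}
On compact subsets of $U$, the set $\Omega\Delta\Omega'$ lies within distance $o(1)$ of $\overline{\Sigma_0}$. Fix an open set $U_0\Subset U$ containing $\{\zeta\leq b+5\delta\}$, and let $E=(\Omega'\setminus\Omega)\cap U_0\setminus T$. Then $E$ lies within distance $o(1)$ of $\overline{\Sigma_0}\setminus\Int D_{-1}$.

Define $\tilde\Omega$ and $\tilde\Omega'$ as follows. Outside $T$ they are $\Omega\cup E$ and $\Omega'\setminus E$. Inside $T$ they are obtained by moving the boundary graphs to $u+z$ and $u'-z$. Near $\partial D_{-1}$ these graphs are $\max(u,u')$ and $\min(u,u')$, so the two definitions fit together. Since $g=g'$ outside $T$, \eqref{Equ_Submod} gives
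\begin{equation}\label{Equ_Swap}
\Per_g(\tilde\Omega)+\Per_{g'}(\tilde\Omega')-\Per_g(\Omega)-\Per_{g'}(\Omega')\leq\Phi(z).
\end{equation}

We now correct these sets at each pair of corresponding vertices $q,q'$. Let $r_*$ be the separation radius in $B(q,r_0)$. Then $r_*\to0$.

If $r_*=0$, then $q=q'$. We restore $\Omega$ and $\Omega'$ in a ball $B(q,r)$. Since \eqref{Equ_Submod} holds as an inequality of measures, this adds at most $2\scH^n(\partial B(q,r))$ to the right side of \eqref{Equ_Swap}. This cost tends to zero with $r$.

If $r_*>0$, we restore $\Omega$ and $\Omega'$ in $B(q,2r_*)$, at a cost of at most $2\scH^n(\partial B(q,2r_*))$. For large $j$, Lemma \ref{Lem_Vertex} applies to the metric $r_*^{-2}g$, and $\tilde\Omega=\Omega\cup\Omega'$ in $B(q,r_*/\varepsilon)$. We apply its diffeomorphism to $\tilde\Omega$. The gain is strictly larger than the cost.

The corrected sets are admissible competitors in (K3). Outside the balls $B(q,r_0/2)$, and also inside $T$, all changes occur within $o(1)$ of both hypersurfaces and at a fixed distance from the vertices. For $x\in\overline E\cap B(q,r_0)$ outside the restored ball we have $\dist(x,q')\geq\dist(x,q)/2$. So \eqref{Equ_SepRad} gives
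\[
\dist(x,\Sigma)\leq\tfrac c4\dist(x,q),\qquad\dist(x,\Sigma')\leq\tfrac c2\dist(x,q').
\]
The $g$- and $g'$-distances agree up to a factor $1+o(1)$. The support of each diffeomorphism lies in $\cN_c(\Sigma,F)$. Hence (K3) gives $\Phi(z)\geq0$, with strict inequality if some $r_*$ is positive. This proves (i).

For (ii), take $z=\chi w^+$. It vanishes on $D$. On $D_{-1}\setminus D$ it equals $w^+$, and $g=g'$ there. So $\Phi(z)=0$. Therefore every $r_*$ is zero, and $F=F'$.

Suppose that $\Sigma$ and $\Sigma'$ meet transversally at a point of $O$. Near that point $\tilde\Omega=\Omega\cup\Omega'$ has a corner. Rounding it gains a fixed amount of area, while the costs at the vertices are arbitrarily small. This gives $\Phi(z)>0$, a contradiction.

Since $\Sigma$ is connected, the closure of each component of $\Sigma\cap O$ meets the graph over $\partial D$. There $w<0$, so no such component lies in $\overline{\Sigma'}$. By Lemma \ref{Lem_Cross}, the two closures are disjoint in $O$. As $F=F'\subset O$, we get $k=0$.
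\end{proof}

\subsection{Limits of normalized differences}
\begin{Lem}\label{Lem_Limit}
There is a constant $C_0$, independent of $V$, with the following property. For any converging sequence of pairs with $m_j>0$, a subsequence of $(w_j,\phi_j)/m_j$ converges in $C^\infty_{loc}(D^\circ)\times V$. The limit $(w,\phi)$ satisfies $-Lw=\phi$ and
\begin{equation}\label{Equ_B}
\int_{D^\circ\setminus D}\psi|w|\leq C_0\big(\|w\|_{L^2(D)}+\|\phi\|_{L^2}\big).
\end{equation}
Moreover, for both signs, with $v=(\pm w)^+$, and for all $\xi\in C_c^\infty(D^\circ\setminus D_3)$,
\begin{equation}\label{Equ_E}
\pm\int\chi\phi v-Q(\chi v,(1-\chi)v)+2Q(v,\xi)+Q(\xi,\xi)\geq0.
\end{equation}
\end{Lem}
\begin{proof}
We first work with the sequence. Constants $C$ are independent of $V$, while the terms $o(1)$ may depend on it. Let $D_V\Subset\Int D$ contain the supports of the elements of $V$.

The difference $\cR=\cA_{g'}-\cA_g$ is $\cR(v)=\int(e^{-\langle\phi,v\rangle}-1)J_g$. For $v$ tending to zero in the Lipschitz norm,
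\begin{equation}\label{Equ_R}
D\cR(v)\xi=-\int\phi\xi+o(\|\phi\|)\,\|\xi\|_{W^{1,1}(D_V)}.
\end{equation}
Let $\bar B=\int_0^1D^2J_g(u+tw)\,dt$, where the derivatives are taken in $(v,\nabla v)$. Define $\cL$ by $\int\bar B[\xi_1,\xi_2]=-\int\xi_1\cL\xi_2$ for compactly supported $\xi_2$. Then $\cL\to L$ smoothly. Subtracting the Euler--Lagrange equations of $u$ and $u'$ gives
\begin{equation}\label{Equ_PDE}
-\cL w=\phi+\mathcal E,
\end{equation}
where $\mathcal E$ is supported in $D_V$ and is $o(\|\phi\|)$ in every $C^l$ norm. Interior estimates give $\|w\|_{W^{1,2}(D_2)}\leq Cm$ and $\|w\|_{W^{1,2}(D_V)}=O(m)$.

Let $\Phi^0$ be defined like $\Phi$, but with $g$ in place of $g'$. Its integrand is a mixed second difference of $J_g$. Hence
\begin{equation}\label{Equ_Phi0}
\Phi^0(z)=\int B_z[z,z-w],\qquad B_z=\int_0^1\!\!\int_0^1D^2J_g\big(u+sz+t(w-z)\big)\,ds\,dt.
\end{equation}
The integrand vanishes almost everywhere on $\{z=0\}\cup\{z=w^+\}$. As $z\to0$, the form $B_z$ converges uniformly to the integrand of $Q$. By \eqref{Equ_R},
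\begin{equation}\label{Equ_Phi}
\Phi(z)=\Phi^0(z)+\int\phi z+o(m)\|z\|_{W^{1,1}(D_V)}.
\end{equation}

Take $z=\chi w^++m\psi$. By \eqref{Equ_Phi0}, $\Phi^0(\chi w^+)\leq Cm^2$. On the support of $\psi$, the graphs $u+\chi w^+$ and $u'-\chi w^+$ are $\max(u,u')$ and $\min(u,u')$. Taylor's formula then gives
\[
\Phi^0(z)-\Phi^0(\chi w^+)\leq m\int\bar B[|w|,\psi]+Cm^2=-m\int|w|\,\cL\psi+Cm^2.
\]
Combining this with Proposition \ref{Prop_Exchange}(i), \eqref{Equ_psi} and \eqref{Equ_Phi}, we get
\[
\int_{D^\circ\setminus D}\psi|w|\leq C_0m\quad\text{for large }j.
\]
So $w/m$ is bounded in $L^1_{loc}(D^\circ)$. Elliptic estimates for \eqref{Equ_PDE} give the convergence and the limit equation. Fatou's lemma gives \eqref{Equ_B}.

Now take $z=\chi w^++m\xi$. Divide the inequality $\Phi(z)\geq0$ by $m^2$ and pass to the limit, using \eqref{Equ_Phi0} and \eqref{Equ_Phi}. With $v=w^+$ for the limit $w$, we obtain
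\[
Q(\chi v+\xi,\chi v+\xi-w)+\int\phi(\chi v+\xi)\geq0.
\]
Here $Q(\chi v,\chi v-w)=-Q(\chi v,(1-\chi)v)$, and $Q(\xi,2\chi v-w)=2Q(v,\xi)-\int\phi\xi$. This is \eqref{Equ_E} with the upper sign. Reversing the pair gives the lower sign.
\end{proof}

\section{Proof of Theorem \ref{Thm_Sard}}\label{Sec_Sard}

We keep the setup of Section \ref{Sec_Graph}. Fix $p>n$. Let $\cW$ be the set of sections $w\in W^{2,p}_{loc}(D^\circ)$ such that $\phi:=-Lw$ lies in $L^p$, vanishes outside $D$, and satisfies \eqref{Equ_B} and \eqref{Equ_E}. This set does not depend on $V$, and it is invariant under multiplication by real numbers. It is closed under convergence of $w$ in $C^1_{loc}(D^\circ)$ together with convergence of $\phi$ in $L^p$.

\begin{Lem}\label{Lem_Linear}
There are a finite-dimensional space $V$ of smooth sections compactly supported in $\Int D$, a bounded linear map $P:C^1(D)\to V$, a number $K>0$ and a nonzero $e\in V$ such that for all $w\in\cW$:
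\begin{enumerate}[(i)]
\item if $\phi+KPw=0$, then $\phi=0$ and $w=0$ on $D$;
\item if $\phi+KPw=e$, then $w>0$ on $G$.
\end{enumerate}
\end{Lem}
\begin{proof}
\textit{Step 1: a priori estimate.} Add the two inequalities \eqref{Equ_E} with $\xi=0$. This gives $\int\chi\phi w\geq Q(\chi w,(1-\chi)w)$. The equation gives $\int(1-\chi)\phi w=Q(w,(1-\chi)w)$. Therefore
\[
\int\phi w\geq Q\big((1+\chi)w,(1-\chi)w\big).
\]
The gradient part of the integrand on the right is
\[
(1-\chi^2)|\nabla w|^2-\tfrac12\nabla\chi^2\cdot\nabla w^2-|\nabla\chi|^2w^2.
\]
Integrating the middle term by parts, we get $\int\phi w\geq-C_1\|w\|^2_{L^2(D)}$.

Let $K\geq2C_1$ and put $h(w):=\phi+K1_Dw$. Then $\int h(w)w\geq\frac K2\|w\|^2_{L^2(D)}$, so
\begin{equation}\label{Equ_L2}
\|w\|_{L^2(D)}\leq2K^{-1}\|h(w)\|_{L^2},\qquad\|\phi\|_{L^2}\leq3\|h(w)\|_{L^2}.
\end{equation}
By \eqref{Equ_B} and the interior $L^p$ estimates for $-L+K1_D$,
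\begin{equation}\label{Equ_W2p}
\|w\|_{W^{2,p}(D')}\leq C(K,D')\|h(w)\|_{L^p}\quad\text{for all }D'\Subset D^\circ.
\end{equation}
In particular, $\|w\|_{C^1(D)}\leq C_K\|h(w)\|_{L^p}$.

\smallskip
\textit{Step 2: positivity.} Let $\theta$ be a smooth section on $D$ with $\theta=1$ on $G$. We claim that if $K$ is large, then $h(w)=K1_D\theta$ implies $w>0$ on $G$.

The section $y=w-\theta$ solves $(-L+K)y=L\theta$ in $\Int D$. So $\Delta|y|\geq(K-C)|y|-C$ there. By \eqref{Equ_L2}, $\|y\|_{L^2(D)}\leq C$. The local bound for subsolutions then gives $|y|\leq C'$ on $D_2$, with $C'$ independent of $K\geq C$.

Fix a smooth $\eta\geq0$ that vanishes on $D_3$ and equals $1$ near $\partial D_2$. If $|y|-C'\eta$ has a positive maximum on $D_2$, it is attained in the interior. At that point $(K-C)|y|\leq C+C'|\Delta\eta|$. Hence $|y|<1$ on $D_3$ once $K$ is large. We fix such a $K$. Then $w>0$ on $G\cap D_3$.

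Let $v=(-w)^+$ on $D^\circ\setminus D_4$. It vanishes wherever $\chi\neq1$. On $G$ we have $\phi=K(1-w)$, so \eqref{Equ_E} with the lower sign reads
\[
-K\int_G(v+v^2)+2Q(v,\xi)+Q(\xi,\xi)\geq0.
\]
Taking $\xi=0$ shows that $v=0$ on $G$. Scaling $\xi$ then shows that $Q(v,\xi)=0$ for all $\xi$. So $v$ is a nonnegative Jacobi field on the collar $D^\circ\setminus D_3$. It vanishes on an open subset of each component, so it vanishes identically.

Thus $w\geq0$ on $D^\circ\setminus D_4$, and $(-L+K1_D)w\geq0$ there. The strong maximum principle proves the claim.

By \eqref{Equ_W2p} and the closedness of $\cW$, the claim is stable. That is, there is $\varepsilon_0>0$ such that
\begin{equation}\label{Equ_Pos}
w\in\cW,\quad\|h(w)-K1_D\theta\|_{L^p}\leq\varepsilon_0\quad\Longrightarrow\quad w>0\text{ on }G.
\end{equation}

\smallskip
\textit{Step 3: reduction to finite rank.} Choose a smooth nonzero section $e$, compactly supported in $\Int D$, with $\|e-K\theta\|_{L^p(D)}\leq\varepsilon_0/2$. Let $\lambda=\min\{1/2,\ \varepsilon_0/(4\|e\|_{L^p})\}$.

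By interpolation with a fine partition of unity on a large compact subset of $\Int D$, we find a bounded finite-rank operator $P$ on $C^1(D)$, whose range consists of smooth sections compactly supported in $\Int D$, such that
\[
KC_K\|w-Pw\|_{L^p(D)}\leq\lambda\|w\|_{C^1(D)}.
\]
Let $V$ be spanned by $e$ and the range of $P$. For $w\in\cW$ and $X=\phi+KPw$ we have $\|X-h(w)\|_{L^p}\leq\lambda\|h(w)\|_{L^p}$. Hence
\[
\|X-h(w)\|_{L^p}\leq2\lambda\|X\|_{L^p}.
\]
Now (i) follows from \eqref{Equ_L2}, and (ii) from \eqref{Equ_Pos}.
\end{proof}

From now on $V$, $P$, $K$ and $e$ are those of Lemma \ref{Lem_Linear}.

\begin{Lem}\label{Lem_Nonlinear}
There are a closed neighborhood $\cK_0$ of $\kappa_0$ and a constant $C$ with the following property. Let $\kappa,\kappa'\in\cK_0$ with $g'=g^\phi$, $\phi\in V$, and put $X=\phi+KP(u'-u)$. Then:
\begin{enumerate}[(i)]
\item $\|\phi\|\leq C\|X\|$;
\item if $X=se$ with $s>0$, then $k=0$ and $\dist(x,\Sigma')\geq s/C$ for all $x\in\overline\Sigma\cap O$.
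\end{enumerate}
\end{Lem}
\begin{proof}
It suffices to show that along any converging sequence of pairs, some subsequence satisfies (i) and (ii) with a fixed constant. If $m_j=0$ there is nothing to prove. Otherwise, let $w\in\cW$ be a limit given by Lemma \ref{Lem_Limit}, with $\phi=-Lw$.

The convergence is smooth on $D$, so $\|w\|_{L^2(D)}+\|\phi\|_{L^2}=1$. Also $X_j/m_j\to\phi+KPw$, and this limit is nonzero by Lemma \ref{Lem_Linear}(i). This proves (i).

If $X_j=s_je$ with $s_j>0$, then $s_j/m_j$ has a positive limit. By Lemma \ref{Lem_Linear}(ii), $w>0$ on $G$. Hence $w_j\geq s_j/C$ on $G$ for large $j$. Proposition \ref{Prop_Exchange}(ii), applied to the reversed pair, shows that $k=0$ and that $\overline{\Sigma_j}$ and $\overline{\Sigma_j'}$ are disjoint in $O$.

The set $\overline{\Sigma_j}\cap\partial O$ is the graph over $\partial D$. There the distance to $\Sigma_j'$ is at least $s_j/C$, since $\Sigma_j'\cap T$ is a uniformly Lipschitz graph. Lemma \ref{Lem_Sep} extends this bound to $\overline{\Sigma_j}\cap O$.
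\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Sard}]
Let $\mathcal F=\{2f_\phi/n:\phi\in V\}$, which is isomorphic to $V$. Choose an open set $O'\subset O\cap U$ that contains $\Sing\Sigma_0$ and lies within distance $c/2$ of it. Shrink $\cK_0$ so that, for all $\kappa\in\cK_0$, the set $\Sing\Sigma$ lies in a fixed compact subset of $O'$, and $O'\subset\cN_c(\Sigma,\emptyset)$.

Fix a metric $g$, and let
\[
Y=\{(\phi,\kappa)\in V\times\cK_0:\Pi(\kappa)=g^\phi\},\qquad X(\phi,\kappa)=\phi+KPu\in V.
\]
The set $Y$ is $\sigma$-compact because $\Pi$ is proper, and $X$ is continuous. So $X(Y)$ is measurable. By Lemma \ref{Lem_Nonlinear}(i), there is a Lipschitz map $\Theta:X(Y)\to V$ with $\Theta(X(\phi,\kappa))=\phi$. We must show that $\Theta(X(Y))$ is a null set. Since $\Theta$ maps a subset of $V$ into $V$, it suffices to show that $X(Y)$ is null.

Fix $X_0\in V$ and let $I=\{s\in\RR:X_0+se\in X(Y)\}$. If $k\geq1$, then $I$ has at most one point, by Lemma \ref{Lem_Nonlinear}(ii).

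If $k=0$, choose for each $s\in I$ a corresponding hypersurface $\Sigma_s$. All their metrics agree with $g$ on $O'$. By (K3), each $\Sigma_s$ is a minimizing boundary in $O'$. By Lemma \ref{Lem_Nonlinear}(ii), their closures in $O'$ are at distance at least $|s-s'|/C$ from one another. So Theorem \ref{Thm_CMSW} applies in $(O',g)$. By (K5), its conclusion fails for every $s\in I$. Hence $I$ has measure zero.

By Fubini's theorem, $X(Y)$ is null.
\end{proof}

\section{Proof of Theorem \ref{Thm_Decomp}}\label{Sec_Decomp}

\begin{proof}[Proof of (i)]
Let $\kappa_j\in\cK$ with $g_j\to g$. After passing to a subsequence, $F_j\to F$, $\Omega_j\to\Omega$, and $\Sigma_j$ converges to a stationary varifold. By monotonicity, the supports converge in Hausdorff distance, so the limit has connected support.

Outside $Z$, condition (K2) bounds the curvature and keeps different sheets apart. The convergence there is therefore smooth, with multiplicity one.

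Each point of the limit support in $U\setminus F$ has a neighborhood that lies in $U\cap\cN_c(\Sigma_j,F_j)$ for all large $j$. So compactness of minimizing boundaries applies there.

Hence the limit is a minimal hypersurface $\Sigma$ of multiplicity one, which bounds $\Omega$ in $U$. It is connected by Theorem \ref{Thm_Ilm}. By Allard's theorem, the convergence is smooth near its regular points.

Every compact subset of $U\cap\cN_c(\Sigma,F)$ lies in $U\cap\cN_c(\Sigma_j,F_j)$ for large $j$. So (K3) passes to the limit. Conditions (K1) and (K2) are closed. The inequalities \eqref{Equ_Conical} pass to the limit for almost every $r$, and then hold for all $r<r_0$ by left continuity. Finally, any open set containing $\Sing\Sigma$ contains $\Sing\Sigma_j$ for large $j$. This preserves (K5).
\end{proof}

\begin{proof}[Proof of (ii)]
By monotonicity and Theorem \ref{Thm_Ilm}, $\Sigma$ has finitely many components, and their closures are disjoint. After shrinking $U$ and $c$, each component is a CMH, whose vertices are the points of $F$ in its closure. So we may assume that $\Sigma$ is connected.

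Shrinking $U$ again, choose $U$ and $Z$ as in the definition of a type, with $\Sing\Sigma\subset\Int Z$.

The set of tangent cones at a vertex is compact. None of them is translation invariant, so $\int_{\BB_1}(a\cdot\nu)^2$ has a positive lower bound over these cones and all unit vectors $a$. Choose $\Lambda\geq\Lambda_0$ so large that this bound is at least $2/\Lambda$, the area ratios are at most $\Lambda$, and $\Lambda^{-2}$ is at most the constant in Definition \ref{Def_CMH}.

The first integral in \eqref{Equ_Conical} tends to zero as $r\to0$, because every tangent varifold is a cone. So (K4) holds for small $r_0$. The remaining conditions also hold for small $r_0$, since the closure of $\overline\Sigma\setminus Z$ is a compact subset of $\Sigma$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{Prop_Stable}}\label{App_Stable}

We construct a sub-calibration, in the spirit of \cite{DP}. By \cite{Si83}, $\Sigma$ is a graph near $q$ over its unique tangent cone $\mathbf C$, and the scale-invariant norms of the graph function tend to zero at $q$. We use this graph to move functions from $\mathbf C$ to $\Sigma$. In a small ball around $q$, $\Sigma$ bounds a set $\Omega$. Let $\nu$ be its outer normal.

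Let $r$ be the radial coordinate and $\gamma=-(n-2)/2$. Let $\varphi_1>0$ be the first eigenfunction of $-(\Delta+|A|^2)$ on the link, with eigenvalue $\mu_1$. Then
\[
L_{\mathbf C}(r^\beta\varphi_1)=\big((\beta-\gamma)^2-\gamma^2-\mu_1\big)r^{\beta-2}\varphi_1,
\]
and the stability of $\mathbf C$ means that $\mu_1\geq-\gamma^2$. We choose a positive function $\phi$ on $\Sigma$ near $q$, and put $\xi=\phi^2/(r\varphi_1)$.

\smallskip\noindent\textit{Case I: $\mu_1>-\gamma^2$.} Take $\phi=r^\gamma\varphi_1$. Then $L_\Sigma\phi\leq-\delta r^{-2}\phi$ near $q$, for some $\delta>0$.

\smallskip\noindent\textit{Case II: $\mu_1=-\gamma^2$.} Since $\Sigma$ is stable near $q$, it carries a positive Jacobi field $\phi$ there \cite{FS}. By the Harnack inequality, normalized blow-ups of $\phi$ subconverge smoothly to positive Jacobi fields on $\mathbf C\setminus\{0\}$.

Such a field is a multiple of $r^\gamma\varphi_1$. Indeed, its first Fourier coefficient is $r^\gamma(\alpha+\alpha'\log r)$, and positivity for all $r$ forces $\alpha'=0$. Every other coefficient is a combination of $r^{\gamma\pm s}$ with $s>0$. It is bounded by a multiple of the first coefficient, so it vanishes.

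Hence blow-ups of $\xi$ subconverge to positive multiples of $r^{2\gamma-1}\varphi_1$. Since $(\gamma-1)^2>0$, we get $L_\Sigma\xi\geq\delta r^{-2}\xi$ near $q$.

\smallskip
In both cases $r^l|\nabla^l\phi|\leq C_l\phi$. Consider the graphs of
\[
u_t=t\phi-Kt|t|\xi\quad\text{over }\{|t|\phi<c_1r\},
\]
where $K=0$ in Case I and $K$ is large in Case II. If $c_1$ and $Kc_1$ are small, then $\partial_tu_t\geq\phi/2$. So these graphs foliate a region containing $U\cap\cN_c(\Sigma,\{q\})$, for some ball $U$ and some $c>0$.

Their upward unit normal field $\mathbf X$ is locally Lipschitz and equals $\nu$ on $\Sigma$. Along the leaf with parameter $t$,
\[
\diverg\mathbf X=-L_\Sigma u_t+O(t^2\phi^2r^{-3}),
\]
where the implied constant does not depend on $K$. In Case I we choose $c_1$ small. In Case II we choose $K$ large and then $c_1$ small. In either case $\diverg\mathbf X$ has the sign of $t$. If $\Omega\Delta\Omega'\Subset U\cap\cN_c(\Sigma,\{q\})$, the divergence theorem gives
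\[
\Per(\Omega';U)-\Per(\Omega;U)\geq\int_{\Omega'\setminus\Omega}\diverg\mathbf X-\int_{\Omega\setminus\Omega'}\diverg\mathbf X\geq0.\qquad\qed
\]

\section{Distance Between Disjoint Hypersurfaces}\label{App_Sep}

The use of the distance function in this way goes back to Ilmanen \cite{Il}.

\begin{Lem}\label{Lem_Sep}
There is $\sigma=\sigma(M,g_0)>0$ with the following property. Assume that $\scH^n(\Sigma_0\setminus D)<\sigma$ and $k=0$. Consider a converging sequence of pairs with $\overline\Sigma\cap\overline{\Sigma'}\cap\overline O=\emptyset$, and let $\varrho=\dist(\cdot,\Sigma')$. Then for large $j$,
\[
\min_{\overline\Sigma\cap\overline O}\varrho\geq\tfrac12\min_{\overline\Sigma\cap\partial O}\varrho.
\]
\end{Lem}
\begin{proof}
Constants $C$ depend only on $(M,g_0)$. We have $\varrho=o(1)$ on $\overline\Sigma$. Also $g=g'$ on a fixed neighborhood of $\overline O\cap\overline{\Sigma_0}$.

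Let $x\in\Sigma\cap O$, and let $x'\in\overline{\Sigma'}$ be a nearest point. Since $\Sigma'$ is minimizing near $x'$, the point $x'$ is regular. Push a small piece of $\Sigma'$ away from $x$ by the normal distance $\eta\dist(\cdot,x')^2$, where $\eta>0$ is small. The distance $\tilde\varrho$ to the new piece is smooth near $x$ and touches $\varrho$ from above at $x$. The Riccati equation and Hessian comparison give, at $x$,
\[
\Delta_M\tilde\varrho\leq C\varrho+C\eta,\qquad\nabla^2\tilde\varrho\leq2/\varrho,\qquad\nabla^2\tilde\varrho(\nabla\tilde\varrho,\cdot)=0.
\]
Since $\Sigma$ is minimal, $\Delta_\Sigma\tilde\varrho$ is the trace of $\nabla^2\tilde\varrho$ over $T_x\Sigma$. This trace equals $(1-|\nabla^\Sigma\tilde\varrho|^2)\Delta_M\tilde\varrho$, plus $|\nabla^\Sigma\tilde\varrho|^2$ times a trace over $n-1$ orthonormal directions. Hence
\[
\Delta_\Sigma\tilde\varrho\leq C\varrho+C\eta+2n|\nabla^\Sigma\tilde\varrho|^2/\varrho.
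\]
Letting $\eta\to0$, we find that $v=\varrho^{-2n}$ satisfies $\Delta_\Sigma v\geq-Cv$ on $\Sigma\cap O$ in the barrier sense, and hence weakly.

Let $S$ be the maximum of $v$ on $\overline\Sigma\cap\overline O$, and $v_0$ its maximum on $\overline\Sigma\cap\partial O$. The function $v$ is Lipschitz, and $\Sing\Sigma$ has zero capacity. So for $t\geq v_0$ we may test with $(v-t)^+$, which gives
\[
\int_{\Sigma\cap O}|\nabla(v-t)^+|^2\leq CS\int_{\Sigma\cap O}(v-t)^+.
\]
For large $j$ we have $\scH^n(\Sigma\cap O)<\sigma$. If $\sigma$ is small, the Sobolev inequality of Hoffman--Spruck \cite{HSp} gives $\|f\|_{L^{2n/(n-2)}}\leq C\|\nabla f\|_{L^2}$ for these test functions. Stampacchia's iteration then yields $S-v_0\leq C\sigma^{2/n}S$. For small $\sigma$ we get $S\leq2v_0$, which proves the lemma.
\end{proof}

\end{document}
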